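\documentclass[11pt]{amsart}
\usepackage[a4paper,text={147mm,230mm},centering]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\m}{\mathbf{m}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Monotone Lagrangians of large minimal Maslov number]
{Infinitely many monotone Lagrangians of large minimal Maslov number}
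\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $N\geq 3$ and $n\geq 2N+2$, we construct infinitely many monotone
Lagrangian submanifolds of $\C^n$ with minimal Maslov number $N$. They have the same
monotonicity constant and are mutually Lagrangian isotopic, but no two are related
by a symplectomorphism. They lie in a ball whose capacity is a universal multiple of
their minimal disk area. As an application, we obtain such families in Fano manifolds
of large index. In $\CP^n$, this covers all possible minimal Maslov numbers $N\geq3$,
apart from a number of exceptions that is bounded independently of $n$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%---------------------------------------------------
\section{Introduction}

A Lagrangian submanifold $L$ of a symplectic manifold $(X,\omega)$ is \emph{monotone}
if area and Maslov index are positively proportional on $\pi_2(X,L)$. The least
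positive Maslov index $N_L$ is its \emph{minimal Maslov number}. A basic problem is to
classify monotone Lagrangians up to symplectomorphisms of $X$ once their classical
invariants are fixed.

When $N_L=2$, the answer is often infinite. After Chekanov's discovery of exotic tori
\cite{Che96}, Auroux \cite{Aur15} found infinitely many monotone tori in $\C^3$ and
Vianna \cite{Via16} found infinitely many in $\CP^2$. Chanda--Hirschi--Wang
\cite{CHW23} lifted the latter to all higher projective spaces. These tori are
distinguished by counting holomorphic disks of Maslov index two.

Larger values of $N_L$ are associated with rigidity. In $\C^n$ one has $N_L\leq n$
\cite{Oh96}. In $\CP^n$, the number $N_L$ divides $2(n+1)$ and is at most $n+1$
\cite{Sei00}, and equality forces $L$ to be homotopy equivalent to $\R\mathbb{P}^n$
\cite{KS21}. See \cite{Dam15} for further topological restrictions. Examples with
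$N_L\geq3$ go back to Polterovich \cite{Pol91}, and many more were found by Oganesyan
and Oganesyan--Sun \cite{Oga18,Oga19,Oga21,OS19}. These include finite collections of
diffeomorphic but inequivalent Lagrangians, whose size grows with the dimension.
Brendel--Piccirilli \cite{BP26} compare the non-toral Lagrangians of Oakley--Usher
\cite{OU16} with their Chekanov-type counterparts. Keating \cite{Kea20} constructed
infinite families with arbitrary Maslov class, but in Brieskorn--Pham hypersurfaces.

This leaves the question whether the phenomenon of Auroux and Vianna is special to
Maslov number two in the standard ambient spaces. Can a Lagrangian isotopy class in
$\C^n$ or $\CP^n$ contain infinitely many inequivalent monotone Lagrangians with
$N_L\geq3$ and a fixed monotonicity constant? To our knowledge, no example was known,
for any value of $N_L\geq 3$. We answer the question affirmatively for every value.

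A \emph{Markov triple} is an unordered triple $\m=(a,b,c)$ of positive integers with
$a^2+b^2+c^2=3abc$. There are infinitely many of them. Let $P_N$ be the mapping torus
of the antipodal map of $S^{N-1}$. For even $N$, it is diffeomorphic to
$S^1\times S^{N-1}$. The \emph{capacity} of a ball of radius $R$ is $\pi R^2$.

\begin{thmx}[Theorem~\ref{thm_main}]\label{thmA}
There is a universal constant $C$ with the following property. For all $N\geq3$,
$n\geq 2N+2$ and $A>0$, there is a family
\[
\{L_\m\mid \m\text{ is a Markov triple}\}
\]
of closed connected monotone Lagrangian submanifolds of $\C^n$ such that
\begin{enumerate}
\item each $L_\m$ has minimal Maslov number $N$, and its disks of Maslov index $N$
have area $A$,
\item the $L_\m$ lie in the ball of capacity $CA$ and are mutually Lagrangian isotopic
in this ball, and
\item for $\m\neq\m'$, no symplectomorphism of $\C^n$ maps $L_\m$ to $L_{\m'}$.
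\end{enumerate}
They are diffeomorphic to $T^2\times P_N\times P_N\times S^{n-2N-2}$, where the last
factor is omitted if $n=2N+2$.
\end{thmx}

The constant $C$ depends on none of $\m$, $N$ and $n$. We can therefore transplant the
whole family to closed manifolds. Recall that the \emph{Gromov width} of $X$ is the
supremum of the capacities of symplectically embedded balls.

\begin{thmx}[Theorem~\ref{thm_closed}]\label{thmB}
Let $(X,\omega)$ be a closed symplectic $2n$-manifold with $[\omega]=c_1(X)$ on
$\pi_2(X)$ and with minimal Chern number $c_X>0$. Let $N\geq3$ be a proper divisor of
$2c_X$. If $n\geq2N+2$ and the Gromov width of $X$ exceeds $CN/2$, then $X$ contains
infinitely many monotone Lagrangians of minimal Maslov number $N$ that are mutually
Lagrangian isotopic, no two of which are related by a symplectomorphism of $X$.
\end{thmx}

\begin{corx}[Corollary~\ref{cor_Fano}]\label{corC}
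There is a universal integer $d_0$ with the following property. Let $X$ be a Fano
manifold with $-K_X=rH$, where $r\in\Z$ and $H$ is ample and globally generated. Equip
$X$ with a K\"ahler form in the class $c_1(X)$. If $2r=dN$ for integers $N\geq3$ and
$d\geq d_0$, then the conclusion of Theorem~\ref{thmB} holds.
\end{corx}

This applies to projective spaces, quadrics, Grassmannians and Fano complete
intersections of large index. For $\CP^n$, we have $r=n+1$, and every minimal Maslov
number has the form $2r/d$. So the corollary misses fewer than $d_0$ of the possible
values $N\geq3$ for each $n$. For each $N\geq 3$, it misses only finitely many of the
possible dimensions.

\begin{remark}
The bounds in Theorem~\ref{thmA} have the optimal order of magnitude. One needs
$n\geq N$ by \cite{Oh96}, and a ball containing $L_\m$ has capacity at least $A$ by
Chekanov's bound on the displacement energy \cite{Che98}. We do not treat the range
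$N\leq n\leq 2N+1$, and we do not estimate $C$ or $d_0$.
\end{remark}

The construction has three steps. First, we move all of Vianna's tori into one compact
subset of the complement of a smooth cubic curve, and take their preimages in
$S^5\subset\C^3$. There is then a single polynomial $f$ such that every disk of Maslov
index two on any of these tori has intersection number one with $\{f=0\}$. Lifting
Vianna's tori through a symplectic reduction is the idea of \cite{CHW23}.

Second, we pass to the quadric fibration
\[
M=\{(x,z)\in\C^3\times\C^N\mid z_1^2+\dots+z_N^2=f(x)\}
\]
and take the bundle of vanishing spheres over each torus. Each disk of Maslov index two
is replaced by an $(N-2)$-sphere of disks of Maslov index $N$. The boundaries of these
disks sweep out a nonzero homology class, from which the original count can be
recovered modulo two. Over a curve in $\C$, such sphere bundles are classical, see
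\cite{Pol91,AD20}. Cycles swept out by disks of minimal Maslov index appear in
\cite{BC12,Dam15}.

Third, we embed the product of a fixed compact part of $M$ and a small ball into
Euclidean space, and place a Polterovich Lagrangian in the ball. This is in the spirit
of the product construction of Audin--Lalonde--Polterovich \cite{ALP94}. The Liouville
flow of $M$ makes the minimal disks so small that they do not leave the embedded
region. The same locality gives Theorem~\ref{thmB}. For related localization results on
small tori in Darboux charts, see \cite{CS16,Bre23}.

Section~\ref{sec_disks} sets up the invariant. The three steps are carried out in
Sections~\ref{sec_tori}, \ref{sec_bundles} and~\ref{sec_embed}.

%---------------------------------------------------
\section{Holomorphic disks of minimal Maslov index}\label{sec_disks}

In this section, we attach a lattice polytope to a monotone Lagrangian. We then show
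that it is determined by a neighborhood whose size is controlled by the minimal disk
area.

\subsection{Lagrangians in affine manifolds}

On $\C^k$, let $\lambda_0=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$ and $\omega_0=d\lambda_0$,
and let $J_0$ be the standard complex structure. We write $B(R)$ for the open ball of
radius $R$ about the origin, $D(\eta)\subset\C$ for the open disk of radius $\eta$, and
$\D$ for the closed unit disk.

By an \emph{affine manifold} we mean a product $Z$ of complex vector spaces and of
hypersurfaces $\{g=0\}$, where $g$ is a polynomial with regular value $0$. Thus $Z$ is
a closed complex submanifold of some $\C^k$, and we restrict $\lambda_0$, $\omega_0$ and
$J_0$ to it. It carries a nowhere vanishing holomorphic volume form, given on a
hypersurface factor by the Poincar\'e residue. A Lagrangian $L\subset Z$ has a Liouville
class $\lambda_L=[\lambda_0|_L]\in H^1(L;\R)$. The squared phase of the volume form
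defines its Maslov class $\mu_L\in H^1(L;\Z)$.

\begin{definition}\label{def_type}
Let $A>0$ and $N\geq2$, and let $L$ be a closed connected Lagrangian in $X$.
\begin{enumerate}
\item If $X$ is affine, then $L$ has \emph{type $(A,N)$} if $\lambda_L=A\kappa$ and
$\mu_L=N\kappa$ for a primitive class $\kappa\in H^1(L;\Z)$.
\item If $X$ is closed, then $L$ has \emph{type $(A,N)$} if the image of
$(\omega,\mu)\colon\pi_2(X,L)\to\R\times\Z$ is $\Z\cdot(A,N)$ and no class in
$\pi_2(X)$ has area $A$.
\end{enumerate}
A \emph{minimal disk} is a pseudoholomorphic disk with boundary on $L$ of Maslov index
$N$, or equivalently of area $A$.
\end{definition}

\subsection{The disk polytope}

Let $L\subset X$ have type $(A,N)$ and dimension $n$. We use tame almost complex
structures $J$, equal to $J_0$ outside a compact set if $X$ is affine. We recall some
standard facts, see \cite{BC07,MS12}.

Every nonconstant $J$-holomorphic disk has area at least $A$, and every nonconstant
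sphere has area greater than $A$. Hence minimal disks do not bubble, and they are simple
by Lazzarini's decomposition theorem \cite{Laz11}. They are all regular for generic $J$.
Since injective points of a simple disk are dense, regularity can be achieved by an
arbitrarily small perturbation of $J$ in any given neighborhood of $L$.

Fix a regular $J$ and a class $\gamma\in H_1(L;\Z)$. Let $\mathcal M(\gamma)$ be the
space of minimal disks $u$ with $[\partial u]=\gamma$, modulo the group
$\mathrm{Aut}(\D,1)$ of automorphisms fixing $1$. It is a closed manifold of dimension
$n+N-2$. For a regular value $p\in L$ of $u\mapsto u(1)$, the fiber
$\mathcal M_p(\gamma)$ is a closed $(N-2)$-manifold. The pairs $(u,\zeta)$ with
$u(1)=p$ and $\zeta\in\partial\D$, modulo $\mathrm{Aut}(\D,1)$, form a circle bundle
over $\mathcal M_p(\gamma)$. Pushing its fundamental class forward by
$(u,\zeta)\mapsto u(\zeta)$, we obtain
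\[
c_L(\gamma)\in H_{N-1}(L;\Z/2).
\]
If $N=2$, we use instead the number $n_L(\gamma)\in\Z/2$ of points of
$\mathcal M_p(\gamma)$.

\begin{definition}
The \emph{support} $\Sigma(L)\subset H_1(L;\Z)$ is the finite set of classes $\gamma$
with $c_L(\gamma)\neq0$ if $N\geq3$, and with $n_L(\gamma)\neq0$ if $N=2$. The
\emph{disk polytope} $\Delta(L)\subset H_1(L;\R)$ is the convex hull of $\Sigma(L)$.
\end{definition}

There is no bubbling in one-parameter families either. By the usual cobordism argument,
$c_L$ and $n_L$ do not depend on $J$ or $p$. For the same reason, they are constant
along an isotopy of Lagrangians of types $(A_t,N)$ in an affine manifold.

Suppose that $X$ is closed or $X=\C^n$, and let $\phi$ be a symplectomorphism of $X$.
Pushing $J$ forward gives
\begin{equation}\label{equ_invariance}
\Delta(\phi(L))=\phi_*\Delta(L).
\end{equation}
For $\C^n$, we use here that a symplectomorphism agrees on any given ball with a
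compactly supported one. In particular, the lattice lengths of the edges of $\Delta(L)$
are symplectic invariants.

\subsection{Locality and products}

For $L$ in an affine manifold $Z$, let $U_r\subset Z$ be the set of points at Euclidean
distance less than $r$ from $L$. Closeness of almost complex structures refers to the
$C^\infty$ topology.

\begin{lemma}\label{lem_local}
Let $L\subset Z$ have type $(A,N)$, and write $A=\pi\rho^2$.
\begin{enumerate}
\item Let $K\subset Z$ be a compact set containing $\overline{U}_\rho$ in its interior.
Let $J$ be defined on a fixed neighborhood of $K$ and sufficiently close to $J_0$
there. If the minimal $J$-disks contained in $K$ are regular, then they compute $c_L$,
or $n_L$ when $N=2$.
\item Let $X$ be closed or affine with $\dim X=\dim Z$. If
$\iota\colon U_{4\rho}\to X$ is a symplectic embedding and $\iota(L)$ has type $(A,N)$,
then $\Sigma(\iota(L))=\iota_*\Sigma(L)$.
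\end{enumerate}
\end{lemma}

\begin{proof}
In the setting of (2), identify $U_{4\rho}$ with its image. Choose a tame $J_X$ on $X$
that equals $J_0$ on $\overline U_{3\rho}$. We claim that all minimal $J_X$-disks lie in
$\overline U_\rho$.

Otherwise, by connectedness, some minimal disk $u$ passes through a point $y\in Z$ at
distance $r\in(\rho,3\rho/2)$ from $L$. Let $B$ be the open Euclidean ball of radius $r$
about $y$. Then $B\cap Z\subset U_{3\rho}$ and $B\cap L=\emptyset$. Since $Z$ is closed,
$u$ restricts to a proper holomorphic curve in $B$ through its center. By Lelong's
inequality, its area is at least $\pi r^2>A$. This contradiction proves the claim.

By Gromov compactness, the minimal disks of every structure close enough to $J_X$ lie
in any prescribed neighborhood of $\overline U_\rho$. This applies in particular to
$(Z,J_0)$ itself.

For (1), cut $J$ off outside $K$ to obtain a structure on $Z$ close to $J_0$. All its
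minimal disks lie in $K$, where it equals $J$. For (2), choose a small regular
perturbation of $J_0$ supported in $U_\rho$, and use it in both $Z$ and $X$. In both
manifolds, the minimal disks lie in $U_{2\rho}$. Hence the moduli spaces coincide.
\end{proof}

\begin{lemma}\label{lem_product}
Let $N\geq3$, and let $L_1\subset Z_1$ and $L_2\subset Z_2$ be Lagrangians of type
$(A,N)$ in affine manifolds. Let $S$ be a closed connected Lagrangian in an affine
manifold $Z_3$, possibly a point, with $\lambda_S=0$ and $\mu_S=0$. Then
$L_1\times L_2\times S$ has type $(A,N)$, and its support is
\[
\bigl(\Sigma(L_1)\times\{0\}\times\{0\}\bigr)\cup
\bigl(\{0\}\times\Sigma(L_2)\times\{0\}\bigr).
\]
\end{lemma}

\begin{proof}
The statement about the type is clear. By Lemma~\ref{lem_local}(1), we may use
$J_1\oplus J_2\oplus J_0$, where $J_1$ and $J_2$ are regular and close to the standard
structures. For reasons of area, a minimal disk is minimal in one of the first two
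factors and constant in the others. Such a disk is regular. Its contribution is the
image of the corresponding class of $L_1$ or $L_2$ under the inclusion of that factor,
and this inclusion is injective on homology.
\end{proof}

%---------------------------------------------------
\section{Monotone tori in the five-sphere}\label{sec_tori}

This section provides infinitely many monotone tori in a fixed compact subset of $\C^3$
whose Maslov classes are all given by the winding number of one polynomial.

\subsection{Vianna's tori in the complement of a cubic}

Let $\varpi\colon S^5\to\CP^2$ be the Hopf map of the unit sphere. We give $\CP^2$ the
reduced symplectic form, for which a line has area $\pi$. We use the following result.

\begin{theorem}[Vianna \cite{Via16}, see also {\cite[Section 4.1]{CHW23}}]
\label{thm_Vianna}
For each Markov triple $\m=(a,b,c)$, there is a monotone torus $V_\m\subset\CP^2$ with
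the following properties.
\begin{enumerate}
\item It is a regular fiber of an almost toric fibration obtained from the standard
toric fibration by nodal trades at the three corners, followed by nodal slides.
\item The convex hull in $H_1(V_\m;\R)$ of the boundaries of the Maslov index two
classes with nonzero signed disk count is a triangle with edges of lattice lengths
$a,b,c$. The counts at its vertices are $\pm1$.
\end{enumerate}
\end{theorem}

Thus $V_\m$ has type $(\pi/3,2)$. A class of Maslov index two is determined by its
boundary, and the counts at the vertices are odd. Hence $\Delta(V_\m)$ is the triangle
in (2).

Set $F=x_1^3+x_2^3+x_3^3$ and $E=\{F=0\}\subset\CP^2$.

\begin{lemma}\label{lem_core}
There is a compact set $\mathcal C\subset\CP^2\setminus E$ such that, after each
$V_\m$ is replaced by its image under a symplectomorphism, the following hold.
\begin{enumerate}
\item The $V_\m$ lie in $\mathcal C$ and are mutually Lagrangian isotopic in
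$\mathcal C$.
\item We have $\mu(\beta)=2\,\beta\cdot E$ for all $\beta\in\pi_2(\CP^2,V_\m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the local descriptions of nodal trades and slides in \cite{Sym03,Eva23}. After
the three nodal trades, the preimage of the boundary of the base is a smooth symplectic
torus $E'$ of degree three. It agrees with the toric boundary outside three small balls
disjoint from the Clifford torus. Hence $\mu(\beta)=2\,\beta\cdot E'$ for disks on the
Clifford torus.

A nodal slide changes the fibration only over a neighborhood of a segment in the
interior of the base. Moreover, the regular fibers of each fibration form a connected
family. So every $V_\m$ is Lagrangian isotopic to the Clifford torus in
$\CP^2\setminus E'$, and the identity $\mu(\beta)=2\,\beta\cdot E'$ persists along the
isotopy.

By Sikorav's theorem \cite{Sik03}, a smooth symplectic surface of degree three in
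$\CP^2$ is isotopic through symplectic surfaces to a smooth cubic curve, and hence to
$E$. Such an isotopy is induced by an ambient symplectic isotopy
\cite[Proposition 4]{Aur97}. We may therefore assume that $E'=E$. This gives (2).

The form $\lambda_0-\frac16\,d\arg F$ on $S^5\setminus\{F=0\}$ descends to a primitive
$\vartheta$ of the symplectic form on $\CP^2\setminus E$. For a disk class $\beta$ on
$V_\m$, we have
\[
\int_{\partial\beta}\vartheta=\omega(\beta)-\frac{\pi}{3}\,\beta\cdot E=0.
\]
So $V_\m$ is exact, and the Liouville flow of $\vartheta$ moves it by Hamiltonian
isotopies.

The Liouville vector field is a positive multiple of the gradient of the exhausting
function $\Phi=\log|x|^2-\frac23\log|F|$. Since $E$ is smooth, $\Phi$ has no critical
points near $E$. Choose $\ell$ greater than all critical values, and set
$\mathcal C=\{\Phi\leq \ell\}$. The backward flow preserves $\mathcal C$ and moves any
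compact subset of $\CP^2\setminus E$ into it. Use it to move each $V_\m$ into
$\mathcal C$. Any two of the resulting tori are joined by a Lagrangian isotopy in
$\CP^2\setminus E$. Flow this isotopy into $\mathcal C$, and join its ends to the two
tori along the flow. This proves (1).
\end{proof}

\subsection{Hopf lifts}

Set
\[
\mathcal K=\varpi^{-1}(\mathcal C),\qquad T_\m=\varpi^{-1}(V_\m).
\]
The $T_\m$ are Lagrangian tori in $\C^3$, and they are mutually Lagrangian isotopic in
the compact set $\mathcal K\subset S^5\setminus\{F=0\}$.

\begin{proposition}\label{prop_Hopf}
The torus $T_\m\subset\C^3$ has type $(\pi/3,2)$ with
$\kappa=\frac1{2\pi}[d\arg F]$. Its disk polytope is a triangle with edges of lattice
lengths $a,b,c$.
\end{proposition}

\begin{proof}
Write $T=T_\m$ and $V=V_\m$. We have
\[
H_1(T;\Z)\cong\pi_2(S^5,T)\cong\pi_2(\CP^2,V).
\]
This identification preserves areas. It also preserves Maslov indices, because
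$T\C^3|_{S^5}$ is the sum of $\varpi^*T\CP^2$ and the trivial bundle spanned by the
position vector $x$, in which the boundary condition is $i\R x$. The intersection number
of a disk with $E$ equals the winding number of $F$ along the lifted boundary. The first
assertion now follows from Lemma~\ref{lem_core}(2).

Let $\bar J$ be a regular structure for $V$ close to the standard one. View
$\C^3\setminus\{0\}$ as the complement of the zero section in $\mathcal O(-1)$. Define
$J$ on it to be standard on the fibers and equal to $\bar J$ on the horizontal spaces of
the Chern connection. If $\bar J$ is standard, then $J=J_0$.

The $J$-holomorphic lifts of a $\bar J$-disk $\bar u$ are the nowhere vanishing
holomorphic sections of $\bar u^*\mathcal O(-1)$. This bundle is holomorphically
trivial. Solving a Dirichlet problem gives such a section $u$ of norm one on
$\partial\D$, unique up to a constant phase. Up to this phase, $u$ depends continuously
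on $(\bar J,\bar u)$. By compactness, for $\bar J$ near the standard structure, the
lifts of all minimal disks lie in a fixed shell $K=\{r_1\leq|x|\leq r_2\}$ with $r_1>0$.
Here $\rho=1/\sqrt3<1$, so we may assume that the interior of $K$ contains
$\overline U_\rho$. Conversely, each minimal $J$-disk in $K$ is such a lift.

The linearized operator of $u$ is an extension of that of $\bar u$ by a Cauchy--Riemann
operator on a line bundle of Maslov index zero. Hence $u$ is regular. Each marked disk
through a point $\bar p\in V$ has exactly one lift through a given point over $\bar p$.
By Lemma~\ref{lem_local}(1), we obtain $n_T(\gamma)=n_V(\varpi_*\gamma)$ whenever
$\kappa(\gamma)=1$.

The kernel of $\varpi_*\colon H_1(T;\Z)\to H_1(V;\Z)$ is generated by the Hopf fiber, on
which $\kappa$ equals $3$. So $\varpi_*$ maps the affine plane $\{\kappa=1\}$
isomorphically onto $H_1(V;\R)$, carrying $\Delta(T)$ to $\Delta(V)$. It identifies the
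lattice $\ker\kappa$ with a sublattice $\Lambda\subset H_1(V;\Z)$ of index three.

The numbers $a,b,c$ are pairwise coprime and $a^2+b^2+c^2\equiv0 \pmod 3$. Hence none
of them is divisible by three. If an edge vector of $\Delta(V)$ is $av$ with $v$
primitive, then $av\in\Lambda$, and so $v\in\Lambda$. The corresponding edge of
$\Delta(T)$ thus has lattice length $a$. The same argument applies to $b$ and $c$.
\end{proof}

%---------------------------------------------------
\section{Sphere bundles in quadric fibrations}\label{sec_bundles}

We now raise the minimal Maslov number from $2$ to any $N\geq3$ without changing the
disk polytope.

\subsection{Construction of the Lagrangians}

Write $q(z)=\sum z_j^2$ in any number of variables, and let
$Q_k=\{q=1\}\subset\C^{k+1}$ for $k\geq1$. The real sphere $S^k\subset Q_k$ is
Lagrangian. The form $\lambda_0$ vanishes on it, and the volume form $\Omega_{Q_k}$ is
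real on it. So its Liouville and Maslov classes vanish.

For a polynomial $f$ on $\C^m$ with regular value $0$, consider the affine manifold
\[
M_f=\{(x,z)\in\C^m\times\C^N\mid q(z)=f(x)\}.
\]
Over $\{f\neq0\}$, a local branch of $\sqrt f$ gives a trivialization
\begin{equation}\label{equ_triv}
(x,z)\longmapsto(x,w)\in\C^m\times Q_{N-1},\qquad w=z/\sqrt{f(x)}.
\end{equation}
A change of branch replaces $w$ by $-w$. For a submanifold $T\subset\{f\neq0\}$, we
define the $S^{N-1}$-bundle
\[
\mathcal S(T)=\bigl\{\bigl(x,\sqrt{f(x)}\,w\bigr)\mid x\in T,\ w\in S^{N-1}\bigr\}
\subset M_f.
\]
Substituting $z=\sqrt f\,w$, we find
\begin{equation}\label{equ_forms}
\lambda_0|_{\mathcal S(T)}=\Bigl(\lambda_0+\tfrac14|f|\,d\arg f\Bigr)\Big|_T,
\qquad
\Omega_{M_f}=\pm f^{\frac N2-1}\,dx_1\wedge\dots\wedge dx_m\wedge\Omega_{Q_{N-1}},
\end{equation}
where the first form on the right is pulled back to $\mathcal S(T)$.

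We now choose $f$ on $\C^3$ once and for all. Fix
$0<\varepsilon<\min_{\mathcal K}|F|$. Let $\chi$ be a cutoff function with compact
support in $\{F\neq\varepsilon\}$ that equals one on an open neighborhood
$\mathcal O\subset B(2)$ of $\mathcal K$. For $\delta>0$, set
\[
f=\delta(F-\varepsilon),\qquad
\lambda_\delta=\lambda_0+\tfrac14\chi\,|f|\,d\arg f.
\]
The difference $\lambda_\delta-\lambda_0$ is $\delta$ times a fixed compactly supported
form. For small $\delta$, the form $d\lambda_\delta$ tames $J_0$. Moser's argument then
gives a compactly supported isotopy from the identity to a diffeomorphism $\psi$ of
$\C^3$ such that $\psi^*\lambda_\delta-\lambda_0$ is exact. We fix $\delta$ so small
that this isotopy keeps $\mathcal K$ inside $\mathcal O$. Note that $f$ and $\psi$
depend on neither $\m$ nor $N$.

By~\eqref{equ_forms}, the submanifold $\mathcal S(\psi(T))$ is Lagrangian in $M=M_f$ for
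every Lagrangian $T\subset\mathcal K$. We define
\[
Y_\m=\mathcal S(\psi(T_\m))\subset M.
\]

\begin{lemma}\label{lem_Y}
The Lagrangian $Y_\m$ has type $(\pi/3,N)$ and is diffeomorphic to $T^2\times P_N$. The
class of a sphere fiber is nonzero in $H_{N-1}(Y_\m;\Z/2)$. Moreover, there is
$R\geq 2$, independent of $\m$ and $N$, such that the $Y_\m$ lie in $M\cap B(R)$ and are
mutually Lagrangian isotopic there.
\end{lemma}

\begin{proof}
Since $|F|>\varepsilon$ on $\mathcal K$, the functions $F$ and $f$ have the same winding
class $\kappa$ on $T_\m$. By Proposition~\ref{prop_Hopf}, the torus $\psi(T_\m)$
satisfies
\[
[\lambda_\delta]=\tfrac\pi3\kappa,\qquad \mu=2\kappa,\qquad
\kappa=\tfrac1{2\pi}[d\arg f].
\]
As $N\geq3$, the projection $Y_\m\to\psi(T_\m)$ is an isomorphism on $H_1$.
By~\eqref{equ_forms}, the Liouville class of $Y_\m$ is $\frac\pi3\kappa$, and its Maslov
class is $(N-2)\kappa+2\kappa=N\kappa$.

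The sphere bundle is the pullback of $P_N\to S^1$ under $\arg f$. Since $\kappa$ is
primitive, this map is homotopic to a projection $T^2\times S^1\to S^1$. Hence
$Y_\m\cong T^2\times P_N$. The fiber class is nonzero modulo two by the Wang sequence.

Finally, for every $T\subset\mathcal K$, we have $|x|<2$ and $|z|^2=|f(x)|$ on
$\mathcal S(\psi(T))$. So any $R$ with $R^2>4+\max_{|x|\leq2}|f|$ works.
\end{proof}

\subsection{Lifting holomorphic disks}

Let $T\subset\C^m\setminus\{f=0\}$ be a closed totally real $m$-manifold whose Maslov
class is twice the winding class of $f$. Let $J$ be an almost complex structure on
$\C^m$ that equals $J_0$ near $\{f=0\}$. In the trivializations~\eqref{equ_triv}, set
$\widetilde J=J\oplus J_0$. This is independent of the branch, and it is the standard
structure of $M_f$ wherever $J=J_0$. So it extends over $\{f=0\}$. The projection
$M_f\to\C^m$ is $(\widetilde J,J)$-holomorphic, and $\widetilde J$ is
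$\mathrm O(N)$-invariant.

By~\eqref{equ_forms}, the disks of Maslov index $N$ on $\mathcal S(T)$ are exactly those
whose projection has Maslov index two.

\begin{lemma}\label{lem_lift}
Let $u$ be a regular $J$-holomorphic disk of Maslov index two on $T$, and let
$p\in\mathcal S(T)$ lie over $u(1)$. The $\widetilde J$-holomorphic lifts $\tilde u$ of
$u$ with boundary on $\mathcal S(T)$ and $\tilde u(1)=p$ are regular and form a sphere
$S^{N-2}$. Their boundaries sweep out a cycle homologous modulo two to a fiber of
$\mathcal S(T)\to T$.
\end{lemma}

\begin{proof}
By positivity of intersections, $u$ meets $\{f=0\}$ exactly once, and transversely.
Reparametrize $u$, fixing $1$, so that this happens at $0$. Then
$f(u(\zeta))=\zeta\, g(\zeta)$, where $g$ is smooth, nowhere zero, and holomorphic near
$0$. Set $h(s)=s\sqrt{g(s^2)}$. This is an odd function with $h(s)^2=f(u(s^2))$.

Let $\tilde u=(u,z)$ be a lift. By the definition of $\widetilde J$, the map
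\[
w(s)=z(s^2)/h(s)\in Q_{N-1}
\]
is holomorphic on $\D\setminus\{0\}$. It is odd, has at most a simple pole at $0$, and is
real on $\partial\D$. By Schwarz reflection,
\begin{equation}\label{equ_lift}
w(s)=v\,s^{-1}+\bar v\,s\qquad\text{for some }v\in\C^N.
\end{equation}
The equation $q(w)=1$ says that $q(v)=0$ and $2|v|^2=1$. Equivalently,
$v=\frac12(e_1+ie_2)$ for an orthonormal pair $e_1,e_2\in\R^N$. Conversely, for each such
pair,
\begin{equation}\label{equ_z}
z(\zeta)=\sqrt{g(\zeta)}\,(v+\bar v\zeta)
\end{equation}
defines a lift. The condition $\tilde u(1)=p$ fixes $e_1$ and leaves
$e_2\in S^{N-2}$ free.

The linearized operator at $\tilde u$ has index $(m+N-1)+N$. Its kernel projects to the
kernel at $u$, which has dimension $m+2$. An element with zero projection is a vertical
field $\xi$. Then $\xi(s^2)/h(s)$ is holomorphic on $\D\setminus\{0\}$, odd, real on
$\partial\D$, and has at most a simple pole. So it has the form~\eqref{equ_lift} for
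some $v'\in\C^N$. Tangency to $Q_{N-1}$ means
\[
v\cdot v'=0,\qquad \operatorname{Re}(\bar v\cdot v')=0,
\]
where the dot is the complex bilinear product. These are three independent real
conditions, because $v$ and $\bar v$ are linearly independent. Hence the kernel at
$\tilde u$ has dimension at most $(m+2)+(2N-3)$. This number equals the index, so
$\tilde u$ is regular.

For $t\in[0,1]$, define $\Theta_t\colon S^{N-1}\to\mathcal S(T)$ in polar coordinates
$(\theta,e_2)\in[0,\pi]\times S^{N-2}$ by
\[
\Theta_t(e_1\cos\theta+e_2\sin\theta)=
\bigl(u(e^{2it\theta}),\,h(e^{it\theta})(e_1\cos\theta+e_2\sin\theta)\bigr).
\]
Since $w(e^{i\theta})=e_1\cos\theta+e_2\sin\theta$, the map $\Theta_1$ sends the
meridians to the boundaries of the lifts, each lift occurring once. So it represents the
cycle swept out by these boundaries. The map $\Theta_0$ parametrizes the fiber over
$u(1)$.
\end{proof}

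\begin{example}\label{ex_Polterovich}
Take $m=1$, $f(x)=x$ and $T=\{|x|=r^2\}$. The projection to $z$ identifies $M_f$
biholomorphically with $\C^N$. It carries $\mathcal S(T)$ to Polterovich's Lagrangian
\cite{Pol91}
\[
P_N(r)=\{re^{i\theta}w\mid\theta\in\R,\ w\in S^{N-1}\}\cong P_N.
\]
A generator $e$ of $H_1(P_N(r);\Z)\cong\Z$ is obtained by letting $\theta$ run from $0$
to $\pi$. Thus $P_N(r)$ has type $(\pi r^2/2,N)$. The circle $T$ bounds one disk of
Maslov index two, and this disk is regular. By Lemma~\ref{lem_lift}, we have
$\Sigma(P_N(r))=\{e\}$.
\end{example}

\begin{proposition}\label{prop_Y}
Under the identification $H_1(Y_\m;\Z)\cong H_1(T_\m;\Z)$, we have
\[
c_{Y_\m}(\gamma)=n_{T_\m}(\gamma)\,[S^{N-1}].
\]
In particular, $\Delta(Y_\m)$ is a triangle with edges of lattice lengths $a,b,c$.
\end{proposition}

\begin{proof}
The torus $T=\psi(T_\m)$ is monotone for $d\lambda_\delta$, which tames $J_0$. Choose a
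small perturbation $J$ of $J_0$, supported near $T$, for which all disks of Maslov index
two are regular. These disks compute $n_{T_\m}$, because $\psi^*J$ is $\omega_0$-tame and
standard outside a compact set.

For $J$ near $J_0$, Gromov compactness bounds these disks uniformly in $C^1$ once they
are normalized as in the proof of Lemma~\ref{lem_lift}. By~\eqref{equ_z}, their lifts lie
in a fixed compact subset of $M$. Moreover, $\widetilde J$ tends to the standard
structure on compact sets as $J\to J_0$. By Lemmas~\ref{lem_local}(1)
and~\ref{lem_lift}, the lifts compute $c_{Y_\m}$.

Choose $p\in Y_\m$ over a regular value $\bar p\in T$ of the evaluation maps. The group
$\mathrm O(N)$ acts transitively on the sphere fibers, so $p$ is a regular value as
well. By Lemma~\ref{lem_lift}, each marked disk through $\bar p$ contributes one fiber
class. This proves the formula. The last assertion follows from Lemma~\ref{lem_Y} and
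Proposition~\ref{prop_Hopf}.
\end{proof}

%---------------------------------------------------
\section{Embeddings into Darboux balls}\label{sec_embed}

In this section, we transfer the family $\{Y_\m\}$ to Euclidean space and to closed
manifolds, and prove the results stated in the introduction.

\subsection{A neighborhood theorem with uniform size}

We need a version of the symplectic neighborhood theorem whose constants do not depend
on the dimension. Norms of tensors are operator norms.

\begin{lemma}\label{lem_nbhd}
Let $H=\{g=0\}\subset\C^k$, where $g$ is a polynomial with regular value $0$. Suppose
that $\|D^2g\|\leq C_1$ on $B(R+2)$ and $|dg|\geq C_2>0$ on $H\cap B(R+2)$. Set
$K=\max(1,C_1/C_2)$ and $\eta=1/(24K)$. Then there is a symplectic embedding
\[
\iota_H\colon\bigl(H\cap B(R+1)\bigr)\times D(\eta)\longrightarrow B(R+3)\subset\C^k.
\]
It preserves the Liouville form up to an exact form. It also preserves the homotopy
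class of the trivialization of the canonical bundle given by the holomorphic volume
form.
\end{lemma}

\begin{proof}
Let $\nu$ be the unit normal field along $H$ with $dg(\nu)=|dg|$. For
$p,p'\in H\cap B(R+2)$, differentiation and Taylor's formula give
\begin{equation}\label{equ_Taylor}
\|d\nu_p\|\leq K,\qquad|\langle p'-p,\nu(p)\rangle|\leq\tfrac K2|p'-p|^2.
\end{equation}
On $W=(H\cap B(R+2))\times D(2\eta)$, define $\Psi(p,t)=p+t\nu(p)$. If
$\Psi(p,t)=\Psi(p',t')$, then $p'-p=t\nu(p)-t'\nu(p')$. Pairing with $p'-p$ and
using~\eqref{equ_Taylor}, we get $|p'-p|^2\leq2\eta K|p'-p|^2$. Hence $p=p'$ and
$t=t'$, so $\Psi$ is injective.

We have $d\Psi(\xi,\tau)=\xi+\tau\nu+t\,d\nu(\xi)$, and the map
$(\xi,\tau)\mapsto\xi+\tau\nu$ is unitary. Let $\omega_W$ be the product form on $W$.
Then $\sigma=\Psi^*\omega_0-\omega_W$ satisfies
\[
\|\sigma\|\leq2K|t|+K^2|t|^2\leq3K|t|\leq\tfrac14.
\]
In particular, $\Psi$ is an open embedding. The radial homotopy in $t$ gives a primitive
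$\alpha$ of $\sigma$ with $|\alpha|\leq3K|t|^2$. The Moser vector field of the path
$\omega_W+s\sigma$ therefore has norm at most
\[
4K|t|^2\leq16K\eta^2<\eta.
\]
Its flow starting in $(H\cap B(R+1))\times D(\eta)$ exists in $W$ up to time one. Let
$\iota_H$ be the time-one map followed by $\Psi$. This is a symplectic embedding into
$B(R+3)$.

The Moser field vanishes to second order at $t=0$. So $\iota_H(p,0)=p$ and
$d\iota_H(\xi,\tau)=\xi+\tau\nu$ there. Along $t=0$, the Liouville forms thus have the
same restriction, and the volume forms agree up to a nowhere zero real factor. The last
two assertions follow, since the domain deformation retracts onto $\{t=0\}$.
\end{proof}

We apply this with the radius $R$ of Lemma~\ref{lem_Y}. For the hypersurface $M$, we
have $g=q(z)-f(x)$. The Hessian of $q$ has norm $2$ in any number of variables, and $f$
is a fixed polynomial on $\C^3$. On $M$, we have
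\[
|dg|^2=|df(x)|^2+4|z|^2\geq|df(x)|^2+4|f(x)|.
\]
The right-hand side has a positive minimum on $\{|x|\leq R+2\}$, because $0$ is a
regular value of $f$. For the hypersurface $Q_k$, we have $|dq|=2|z|\geq2$. Hence
\emph{a single universal number $\eta\leq 1/24$ works in Lemma~\ref{lem_nbhd} for $M$
and for $Q_k$, for all $N$ and $k$.}

\subsection{Lagrangians in Euclidean space}

\begin{theorem}[Theorem~\ref{thmA}]\label{thm_main}
Set $\rho=\eta/6$ and $C=(2R+7)^2/\rho^2$. Let $N\geq3$, $n\geq2N+2$ and $A>0$. The ball
of capacity $CA$ in $\C^n$ contains Lagrangians $L_\m$ of type $(A,N)$, mutually
Lagrangian isotopic in the ball, such that $\Delta(L_\m)$ is a tetrahedron with edges of
lattice lengths
\begin{equation}\label{equ_edges}
a,\ b,\ c,\ 1,\ 1,\ 1.
\end{equation}
They have the diffeomorphism type stated in Theorem~\ref{thmA}, and no two are related
by a symplectomorphism.
\end{theorem}

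\begin{proof}
By rescaling, it suffices to treat $A=\pi\rho^2$. Note that $A<\pi/3$.

\emph{Step 1: shrinking.} The Liouville field of $\lambda_0|_M$ is the gradient of
$\frac14(|x|^2+|z|^2)$ on $M$. Its backward flow is defined for all times and preserves
$M\cap B(R)$. Let $Y'_\m$ be the image of $Y_\m$ under the backward flow for time
$\log(\pi/3A)$. It is joined to $Y_\m$ through Lagrangians of types $(A_t,N)$. So
$Y'_\m$ has type $(A,N)$ and the same disk polytope as $Y_\m$. By Lemma~\ref{lem_Y}, the
$Y'_\m$ are mutually Lagrangian isotopic in $M\cap B(R)$.

\emph{Step 2: taking a product.} Set $k=n-2N-2$ and
\[
Z=M\times\C^N\times Q_k,\qquad \widehat L_\m=Y'_\m\times P_N(\sqrt2\rho)\times S^k,
\]
where the last factors are omitted if $k=0$. Then $\dim_\C Z=(N+2)+N+k=n$. By
Example~\ref{ex_Polterovich} and Lemma~\ref{lem_product}, the Lagrangian
$\widehat L_\m$ has type $(A,N)$. Its disk polytope is the convex hull of the triangle
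$\Delta(Y_\m)\times\{0\}\times\{0\}$ and the point $(0,e,0)$. Since $e$ generates a
direct summand of $H_1(\widehat L_\m;\Z)$, the three edges at this point have lattice
length one. Together with Proposition~\ref{prop_Y}, this gives~\eqref{equ_edges}.

\emph{Step 3: embedding.} Consider the open subset
\[
Z^\circ=\bigl(M\cap B(R+1)\bigr)\times B(\eta)\times\bigl(Q_k\cap B(R+1)\bigr)\subset Z,
\]
which does not depend on $\m$. It contains the $4\rho$-neighborhood of $\widehat L_\m$,
because $4\rho<1$ and $(4+\sqrt2)\rho<\eta$. Define
\[
\iota\colon Z^\circ\to\C^{N+3}\times\C^{k+1}\times\C^{N-2}=\C^n,\qquad
\iota(p,t,p')=\bigl(\iota_M(p,t_1),\,\iota_{Q_k}(p',t_2),\,t_3,\dots,t_N\bigr).
\]
If $k=0$, we set instead $\iota(p,t)=(\iota_M(p,t_1),t_2,\dots,t_N)$. By
Lemma~\ref{lem_nbhd}, $\iota$ is a symplectic embedding that preserves Liouville and
Maslov classes. Its image lies in $B(2R+7)$, which has capacity $CA$.

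Set $L_\m=\iota(\widehat L_\m)$. These Lagrangians have type $(A,N)$. The isotopies of
Step~1 make them mutually Lagrangian isotopic in $\iota(Z^\circ)$. Their diffeomorphism
type is given by Lemma~\ref{lem_Y}. By Lemma~\ref{lem_local}(2), we have
$\Delta(L_\m)=\iota_*\Delta(\widehat L_\m)$. The multiset~\eqref{equ_edges} determines
$\m$, so the last assertion follows from~\eqref{equ_invariance}.
\end{proof}

\subsection{Lagrangians in closed manifolds}

\begin{theorem}[Theorem~\ref{thmB}]\label{thm_closed}
Let $(X,\omega)$ be a closed symplectic $2n$-manifold with $[\omega]=c_1(X)$ on
$\pi_2(X)$ and minimal Chern number $c_X>0$. Let $N\geq3$ be a proper divisor of $2c_X$
with $n\geq2N+2$. Suppose that there is a symplectic embedding $j$ of the ball of
capacity $CN/2$ into $X$, and take $A=N/2$ in Theorem~\ref{thm_main}. Then the
Lagrangians $j(L_\m)$ are monotone with minimal Maslov number $N$. They are mutually
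Lagrangian isotopic, and no two are related by a symplectomorphism of $X$.
\end{theorem}

\begin{proof}
The boundary of any disk on $j(L_\m)$ also bounds a disk in the embedded ball, and the
two disks differ by a sphere. So the image of $(\omega,\mu)$ is generated by $(N/2,N)$
and
\[
(c_X,2c_X)=\frac{2c_X}{N}\,\Bigl(\frac N2,N\Bigr).
\]
By assumption, $2c_X/N$ is an integer greater than one. Hence the image is
$\Z\cdot(N/2,N)$, and no sphere has area $N/2$. That is, $j(L_\m)$ has type $(N/2,N)$.

After rescaling the symplectic form, apply Lemma~\ref{lem_local}(2) to the composition
of $j$ with the embedding $\iota$ from the proof of Theorem~\ref{thm_main}. It shows that
$\Delta(j(L_\m))$ has the edge lengths~\eqref{equ_edges}.
By~\eqref{equ_invariance}, the $j(L_\m)$ are pairwise inequivalent. The Lagrangian
isotopies are the images of those in the ball.
\end{proof}

\begin{corollary}[Corollary~\ref{corC}]\label{cor_Fano}
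Let $d_0$ be an integer greater than $\max(C,7)$. Let $X$ be a Fano manifold with
$-K_X=rH$, where $r\in\Z$ and $H$ is ample and globally generated, and let $\omega$ be a
K\"ahler form in the class $c_1(X)$. If $2r=dN$ for integers $N\geq3$ and $d\geq d_0$,
then $(X,\omega)$ satisfies the hypotheses of Theorem~\ref{thm_closed}.
\end{corollary}

\begin{proof}
A Fano manifold is simply connected, so $c_X$ is a positive multiple of $r$. Hence $N$
is a proper divisor of $2c_X$. By the Kobayashi--Ochiai bound $r\leq n+1$ \cite{KO73},
we have
\[
n\geq r-1\geq4N-1\geq2N+2.
\]
An ample and globally generated line bundle has Seshadri constant at least one at every
point \cite[Example 5.1.18]{Laz04}. So the Seshadri constants of $-K_X$ are at least
$r$. By a theorem of McDuff--Polterovich, the Gromov width of a K\"ahler form in an
ample class is at least the Seshadri constant of that class at any point
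\cite[Theorem 5.1.22]{Laz04}. The Gromov width of $X$ is therefore at least
$r=dN/2>CN/2$.
\end{proof}

\end{document}
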